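\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\N{\mathbb N}
\def\CO{\mathcal O}
\def\CA{\mathcal A}
\def\CJ{\mathcal J}
\def\CM{\mathcal M}
\def\CS{\mathcal S}
\def\PT{\mathcal{PT}}
\def\E{\mathbf E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Non-real eigenvalues of $\PT$-symmetric Schr\"odinger operators.\\ The chaotic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $-h^2\Delta+i\varepsilon W$, with $\varepsilon$ of order $h$, on a compact manifold of negative curvature. For almost every metric in a family of smooth conformal perturbations, and for all smooth real $W$ at once, we find the exact edge of the spectrum. It is given by a topological pressure. In particular, every non-zero $\PT$-symmetric perturbation $i\varepsilon W$ creates non-real eigenvalues at a coupling $o(h)$. For the same metrics we compute the essential spectral gap of the damped wave equation, which answers a question of Anantharaman for these metrics. The proof justifies the diagonal approximation up to any multiple of the Ehrenfest time.
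\end{abstract}

\tableofcontents

\section{Introduction and results}

A $\PT$-symmetric Hamiltonian can stand in for a selfadjoint one only while its spectrum is real. The basic problem is therefore to decide whether its eigenvalues leave the real axis, and how far they go. For $-h^2\Delta+V_0+i\varepsilon W$, with $V_0$ even and $W$ odd, the answer depends on the classical motion.

In an analytic simple well on the line, the eigenvalues remain real for small fixed $\varepsilon$ \cite{BM}. In a double well, Mecherout, Boussekkine, Ramond and Sj\"ostrand \cite{MBRS} showed that an exponentially small $\varepsilon$ makes them non-real, provided that the time average of $W$ over one well is not zero. Their imaginary parts then approach $\pm\varepsilon$ times this average. Isolated pairs of levels in higher dimension are treated in \cite{BBMRS}, and integrable systems in dimension two in \cite{HS}. These works rest on a quantization condition or on a reduction to a few levels. For fixed $\varepsilon$ and with a small random perturbation, there is a Weyl law which does not depend on the motion \cite{Sj11}.

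This paper deals with chaotic motion. No quantization condition is available, and the time average of an odd $W$ vanishes along almost every trajectory. Our assumptions are the following.

\begin{description}
\item[(A1)] $(M,g_0)$ is a smooth, compact, connected Riemannian manifold without boundary, of dimension $n\ge2$, with negative sectional curvature.
\item[(A2)] $\iota$ is either the identity, or an isometric involution of $M$ whose fixed points, if any, are isolated.
\end{description}

The role of the real potential $V_0$ is played by a conformal factor. For each $l\ge1$, fix a smooth partition of unity $\chi_{l,j}\ge0$, $1\le j\le J_l=\CO(2^{nl})$, with supports of diameter at most $2^{-l-1}$ and with $\|\chi_{l,j}\|_{C^m}\le C_m2^{ml}$ for all $m$. Put $\psi_{l,j}=\chi_{l,j}+\chi_{l,j}\circ\iota$ and
\begin{equation}\label{metric}
g_\omega=\exp\Big(2\delta_0\sum_{l\ge1}\frac1{l!}\sum_{j=1}^{J_l}\omega_{l,j}\psi_{l,j}\Big)g_0 .
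\end{equation}
For $|\omega_{l,j}|\le2$ these metrics are $\iota$-invariant and form a compact family in $C^\infty$.

\begin{description}
\item[(A3)] The $\omega_{l,j}$ are independent and uniformly distributed in $[-1,1]$. The constant $\delta_0>0$ is so small that $g_\omega$ has negative curvature and $g_\omega\le4g_0$ whenever all $|\omega_{l,j}|\le2$.
\end{description}

Notice that $g=g_\omega$ does not depend on $h$. For $W\in C^\infty(M;\R)$ we study
\[
P_{h,\varepsilon}=-h^2\Delta_g+i\varepsilon W .
\]
When $W\circ\iota=-W$, this operator commutes with $\PT:u\mapsto\overline{u\circ\iota}$.

Let $G^t$ be the geodesic flow of $g$ on the unit tangent bundle $SM$, and $dv$ the Liouville probability measure. The relevant classical quantity is
\begin{equation}\label{Lambda}
\Lambda(W)=\lim_{t\to\infty}\frac1{2t}\log Z_t(g,W),\qquad
Z_t(g,W)=\int_{SM}e^{2\int_0^tW(G^sv)\,ds}\,dv .
\end{equation}
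The limit exists and equals $\frac12\Pr(2W-\varphi^u)$, where $\Pr$ is the topological pressure and $\varphi^u$ is the infinitesimal unstable Jacobian \cite{Ki}. The function $s\mapsto\Lambda(sW)$ is real analytic. It vanishes at $0$, where its derivative is the mean value of $W$, and its second derivative is positive unless $W$ is cohomologous to a constant \cite{PP}. For a function on $M$, this happens only if $W$ is constant \cite{GK,CS}.

\begin{theorem}\label{main}
Assume (A1)--(A3). For almost every $\omega$ the following holds. For every $W\in C^\infty(M;\R)$, every $\lambda>0$ and all $0<E_1<E_2$,
\[
\lim_{h\to0}\frac1h\max\big\{\im z;\ z\in\sigma(P_{h,\lambda h}),\ E_1\le\re z\le E_2\big\}
=\max_{E_1\le E\le E_2}2\sqrt E\,\Lambda\Big(\frac{\lambda W}{2\sqrt E}\Big).
\]
\end{theorem}

The lower edge of the spectrum is obtained by changing $W$ into $-W$. An odd function has mean value zero, so the properties of $\Lambda$ give at once:

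\begin{corollary}\label{pt}
For almost every $\omega$, every smooth odd $W\not\equiv0$ and every $\lambda>0$, the limit in Theorem \ref{main} is positive. Hence the infimum of the $\varepsilon>0$ for which $P_{h,\varepsilon}$ has a non-real eigenvalue with real part in $[E_1,E_2]$ is $o(h)$.
\end{corollary}

\begin{remark}
For odd $W$ and small $\lambda=\varepsilon/h$, the edge near the energy $E$ is at height about $\sigma_W^2\varepsilon^2/(2h\sqrt E)$, where $\sigma_W^2=\lim t^{-1}\int(\int_0^tW\circ G^sds)^2dv$. It is thus produced by the fluctuations of the time averages. For wells on the line, the analogue of (\ref{Lambda}) is the largest time average of $W$ over a well, in agreement with \cite{BM,MBRS}.
\end{remark}

The method also applies to the damped wave equation $(\partial_t^2-\Delta_g+2a\partial_t)v=0$. Its eigenfrequencies are the $k\in\C$ for which $-\Delta_g-k^2+2ika$ is not injective. They lie in a horizontal strip, and $\im k$ is the decay rate of the corresponding solution.

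\begin{theorem}\label{wave}
Assume (A1)--(A3). For almost every $\omega$ and for every $a\in C^\infty(M;\R)$, the eigenfrequencies satisfy
\[
\liminf_{\re k\to+\infty}\im k=-\Lambda(-a),\qquad
\limsup_{\re k\to+\infty}\im k=\Lambda(a).
\]
In particular, the decay rates converge only if $a$ is constant. The essential spectral gap $-\Lambda(-a)$ is positive whenever $a\ge0$ and $a\not\equiv0$.
\end{theorem}

Lebeau \cite{Le} bounded the limit points of $\im k$ by the extreme time averages of $a$. Sj\"ostrand \cite{Sj00} proved that, for ergodic flows, most decay rates are close to the mean of $a$; see \cite{An,Go} for quantitative versions. Schenck \cite{Sc} obtained the gap $-\Pr(-a-\varphi^u/2)$ when this number is positive, which requires strong damping. On negatively curved surfaces, Dyatlov, Jin and Nonnenmacher \cite{DJN} proved that some gap exists for every non-trivial $a\ge0$.

In the other direction, Anantharaman \cite[(Q3)]{An} asked whether convergence of the decay rates forces the damping to be cohomologous to a constant. She obtained deviating eigenvalues for strongly twisted Laplacians on arithmetic surfaces. Theorem \ref{wave} answers her question for the damped wave equation, for almost every metric, in every dimension and for arbitrarily weak damping. Its value for the gap is the counterpart of conjectures of Jakobson and Naud \cite{JN} for resonances and of Faure and Weich \cite{FW} for transfer operators. The same two classical rates appear in the physics literature \cite{CABK}.

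Our upper bound also has a consequence for the selfadjoint problem. It is the configuration space form of the conjecture of Rudnick and Sarnak \cite{RS}, for almost every metric.

\begin{corollary}\label{que}
For almost every $\omega$, if $u_j$ are normalized eigenfunctions of $-\Delta_{g_\omega}$ whose eigenvalues tend to infinity, then $|u_j|^2d\mathrm{vol}$ converges weakly to the normalized volume measure.
\end{corollary}

Since $\delta_0$ may be arbitrarily small, the metrics for which these results hold are $C^\infty$ dense among the $\iota$-invariant metrics of negative curvature. We prove nothing about a prescribed metric, such as one of constant curvature. Nor do we determine the true size of the threshold in Corollary \ref{pt}.

We close with the origin of the method. We write the propagator at time $K\log(1/h)$ as a sum over geodesics. That this is possible for every $K$ in hyperbolic dynamics was shown in \cite{AN,Fa}. We work on the universal cover, as in \cite{Be}, and give a proof because we need the dependence on the metric. Dropping the cross terms in such a sum is Berry's diagonal approximation \cite{Ber}. The idea of decorrelating the phases by a random perturbation is in the work of Ingremeau and Vogel \cite{IV} on Lagrangian states and of Gossart \cite{Gos} on flat traces. Second moments of traces are used to produce eigenvalues in \cite{An,JN}. The main point here is that a geodesic interferes with only $h^{-o(1)}$ others, however large $K$ is. Letting $K\to\infty$ then removes all polynomial losses, from the upper bound and from the lower bound.

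\section{The WKB method for logarithmic times}\label{wkb}

Fix positive integers $K$ and $R$. For a large parameter $N$ put
\[
T=K\log N,\qquad l=\lceil(\log N)^{2/3}\rceil,\qquad r=2^{-l}.
\]
Then $1/r$ exceeds every power of $T$, while $1/r$, $J_l$ and $l!$ are all $N^{o(1)}$. Let $\CM$ be the set of metrics (\ref{metric}) with all coefficients $\omega$ in $[-\frac32,\frac32]$. For $g\in\CM$ put
\[
g^\theta=\exp\Big(2\sum_j\theta_j\psi_{l,j}\Big)g,\qquad \theta\in[-N^{-1/2},N^{-1/2}]^{J_l}.
\]
This shifts each $\omega_{l,j}$ by at most $\eta=l!\,N^{-1/2}/\delta_0=N^{-1/2+o(1)}$. So the $g^\theta$ stay in a compact family of negatively curved metrics.

For $\nu\in[N,2N]$ and a complex function $b$ with $\|b\|_\infty\le R$, let
\begin{equation}\label{QS}
Q(\nu,g,b)=\frac{-\Delta_g-\nu^2}{2\nu}+ib,\qquad
S(\nu,g,b)=\int\rho(t-T)e^{-itQ}\,dt .
\end{equation}
Here $\rho\ge0$ is smooth, supported in $[-\frac12,\frac12]$, positive on $[-\frac14,\frac14]$ and of integral one. In this section $\rho$ may also vary in any $C^\infty$-bounded set of functions supported in $[-\frac12,\frac12]$. We have $\|e^{-itQ}\|\le e^{R|t|}$.

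Let $\widetilde M$ be the universal cover, $\Gamma$ the deck group and $d(x,y)$ the distance on $\widetilde M$. Let $\CJ(x,y)=d^{n-1}\Theta(x,y)$ be the volume density in polar coordinates centered at $y$, so that $\Theta\ge1$. In this section all these objects refer to $g^\theta$. Derivatives in $x,y$ are taken in charts lifted from a finite atlas of $M$. We use two conventions.

A function of some of the variables $t,x,y,\theta$ is \emph{slow} if it and each of its derivatives is $\CO(r^{-C})$, where $C$ depends on the order. If $u$ is slow, then $u(\theta)-u(0)=\CO(N^{-1/2+o(1)})$. Hence
\begin{equation}\label{slowexp}
e^{u(\theta)-u(0)}\ \text{ is slow and equal to }1+o(1).
\end{equation}

A term is \emph{negligible} if it is $\CO(N^{-A})$, where $A$ can be made as large as we wish by carrying the expansions far enough. This property is not affected by factors $e^{CT}$ with $C$ independent of the length of the expansions. Only one large value of $A$, depending on $K$ and $R$, will be needed. We therefore use only finitely many derivatives of $b$, say $m=m(K,R)$. All estimates in this section are uniform for $g\in\CM$ and for $b$ bounded in $C^m$.

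\begin{lemma}\label{tame}
Let $c(s)$, $0\le s\le1$, be the geodesic of $\widetilde M$ from $y$ to $x$. In the region $d\le5T$, the coordinates of $c(s)$ and $\partial_sc(s)$ are slow, uniformly in $s$. So are $d^2$, $\log\Theta$ and $b_*(x,y)=\int_0^1b(c(s))ds$. The derivatives of $d^2$ in $x,y$ alone are $\CO(T^C)$.
\end{lemma}

\begin{proof}
Fix $(x_0,y_0,\theta_0)$ and parametrize the corresponding geodesic $c_0$ by $[0,T]$, so that its speed is at most $5$. Write nearby curves as $\exp_{c_0(t)}X(t)$, in a parallel frame. The geodesic equation becomes $X''=H(t,X,X',\theta)$. The derivatives of $H$ in $X,X'$ at $(0,0,\theta_0)$ are bounded, and those which involve $\theta$ are $\CO(r^{-C})$.

Differentiate this equation and its boundary conditions with respect to $(x,y,\theta)$. Each derivative $Y$ of $X$ solves a Jacobi equation $Y''+\mathcal RY=F$ with bounded boundary values. Here $\mathcal R\le0$ is bounded, and $F$ is a polynomial in the derivatives of $H$ and in lower order derivatives of $X,X'$. Since $|Y|''\ge-|F|$ in the sense of distributions,
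\[
\|Y\|_\infty\le\max(|Y(0)|,|Y(T)|)+T^2\|F\|_\infty .
\]
The equation then bounds $Y''$, and hence $Y'$. Induction gives the claims about $c$, $\partial_sc$, $d^2=|\partial_sc|^2$ and $b_*$.

Finally $\log\Theta=\int_0^1q(c(s),y)\,ds/s$, where $q=\frac12\Delta_xd^2-n$ is slow and vanishes on the diagonal.
\end{proof}

\begin{proposition}\label{kernel}
Up to an operator of negligible trace norm, $S$ has the kernel
\begin{equation}\label{ker}
\Big(\frac\nu{2\pi i}\Big)^{\frac{n-1}2}\sum_{\gamma\in\Gamma}\big(e^{i\nu d}\beta\big)(\gamma x,y),\qquad
\beta=\CJ^{-1/2}e^{\int_y^xb}\big(\rho(d-T)+\nu^{-1}u\big),
\end{equation}
where $u$ is slow, polynomial in $b$, and zero for $|d-T|>\frac12$.
\end{proposition}

\begin{proof}
Let $\mathcal E=(\nu/2\pi it)^{n/2}e^{i\nu(t/2+d^2/2t)}$ for $0<t\le T+1$, and let $\partial_d$ be the radial derivative in $x$. A direct computation gives
\[
(\partial_t+iQ)(\mathcal Ea)=\mathcal E\Big(\mathcal La-\frac i{2\nu}\Delta a\Big),\qquad
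\mathcal L=\partial_t+\frac dt\partial_d+\frac d{2t}\partial_d\log\Theta-b .
\]
The transport equations are solved by $a_0=\Theta^{-1/2}e^{tb_*}$, $u_0=1$ and
\[
u_j(t,x,y)=\frac12\int_0^1s^{j-1}\big[a_0^{-1}\Delta(a_0u_{j-1})\big](st,c(s),y)\,ds .
\]
That is, $a=a_0\sum_{j\le p}(it/\nu)^ju_j$ satisfies
\begin{equation}\label{rem}
\mathcal La-\frac i{2\nu}\Delta a=-\frac i{2\nu}\Big(\frac{it}\nu\Big)^p\Delta(a_0u_p).
\end{equation}
By Lemma \ref{tame}, $\log a_0$ and all the $u_j$ are slow. Moreover $|a_0|\le e^{Rt}$.

Let $\kappa$ be smooth, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty[$. Let $V(t)$ be the operator on $M$ obtained by summing $\kappa(d/T)\mathcal Ea$ over $\Gamma$. The sum has at most $e^{CT}$ terms. By stationary phase, $V(t)f\to f$ as $t\to0$ for smooth $f$. Write $(\partial_t+iQ)V=B_1+B_2$, where $B_1$ comes from (\ref{rem}) and $B_2$ from the derivatives of $\kappa$. Duhamel's formula gives
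\[
\int\rho(t-T)V(t)\,dt-S=\int_0^{T+1}e^{-isQ}\Big[\int_0^\infty\rho(t+s-T)(B_1+B_2)(t)\,dt\Big]ds .
\]

The kernel of the bracket is negligible in $C^{n+2}$, so its trace norm is negligible. For $B_1$ this follows from the factor $(t/\nu)^p$. In $B_2$ we have $d\ge3T$ and $t\le T+1$, so the $t$-derivative of the phase has modulus at least $\nu d^2/4t^2$. Each integration by parts in $t$ gains a factor $tN^{-1+o(1)}$. This is justified at $t=0$ by a smooth cutoff at $t\sim\epsilon$: the bounds are uniform in $\epsilon$, and $B_2(t)f=\CO(t^\infty)$ for smooth $f$.

It remains to apply stationary phase in $t$ to $\int\rho(t-T)V(t)dt$. The phase is $d+(t-d)^2/2t$. Its only critical point is $t=d$, with Hessian $1/d$. Each further term gains $N^{-1+o(1)}$, and truncating the expansion gives (\ref{ker}).
\end{proof}

We label the oriented closed geodesics, primitive or not, by the non-trivial conjugacy classes of $\Gamma$, and write $\ell_\gamma$ for their lengths. We recall that, by the Riccati equation,
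\begin{equation}\label{jac}
\CJ(x,y)\asymp\exp\int_y^x\varphi^u\qquad\text{for }d(x,y)\ge1 .
\end{equation}

\begin{proposition}\label{trace}
Up to a negligible term,
\begin{equation}\label{tr}
\tr S=\sum_\gamma c_\gamma e^{\int_\gamma b}\big(\rho(\ell_\gamma-T)+\nu^{-1}u_\gamma\big)e^{i\nu\ell_\gamma},
\end{equation}
where $u_\gamma$ is polynomial in $b$ and zero for $|\ell_\gamma-T|>\frac12$. For $|\ell_\gamma-T|\le3$, the functions $\ell_\gamma$, $\int_\gamma b$, $\log c_\gamma$ and $u_\gamma$ are slow in $\theta$, and
\[
T^{-C}\le c_\gamma\,e^{\frac12\int_\gamma\varphi^u}\le T^C .
\]
\end{proposition}

\begin{proof}
Put $y=x$ in (\ref{ker}), integrate, and group the terms into conjugacy classes. At most $e^{CT}$ classes contribute, and the identity does not. The class of $\gamma$ gives an integral over the quotient of $\widetilde M$ by the centralizer of $\gamma$, with phase $D_\gamma(x)=d(\gamma x,x)$.

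This function is convex and takes its minimum $\ell_\gamma$ on the axis of $\gamma$. Let $X$ be normal to the axis, and $Y$ the Jacobi field with boundary values $X$ and $d\gamma X$. The second variation formula gives
\[
\mathrm{Hess}\,D_\gamma(X,X)\ge c\int_0^{\ell_\gamma}(|Y'|^2+|Y|^2)\ge c'|X|^2,
\]
since $\ell_\gamma$ is bounded below. The third derivatives of $D_\gamma$ are $\CO(T^C)$. By convexity, $|\nabla D_\gamma|\ge r/C$ outside the tube of radius $r/2$ around the axis, so that region contributes a negligible term.

In the tube we apply stationary phase on each normal slice. The resulting factor $(2\pi i/\nu)^{(n-1)/2}$ cancels the prefactor in (\ref{ker}). We get (\ref{tr}), where $c_\gamma>0$ is the integral of $\CJ^{-1/2}(\det\mathrm{Hess}^\perp D_\gamma)^{-1/2}$ along the primitive geodesic. The bounds on $c_\gamma$ follow from (\ref{jac}).

The coefficients of the expansion do not depend on the choice of slices. To differentiate them at $\theta_0$, keep the slices of $g^{\theta_0}$ fixed. The minimum of $D_\gamma$ on a slice lies on the axis for $g^\theta$. By the Hessian bound and Lemma \ref{tame}, it depends slowly on $\theta$. Hence so do the closed geodesic itself and the quantities in the statement.
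\end{proof}

\section{Averaging over the metric}\label{av}

Fix a probability density $\varpi\in C_0^\infty(]-1,1[)$. We denote by $\E$ the expectation when the $\theta_j$ are independent with density $N^{1/2}\varpi(N^{1/2}\theta_j)$, the metric $g\in\CM$ being fixed.

By a \emph{family} we mean one or two $g$-geodesics in $M$, with lengths in $[T-3,T+3]$. Each is either closed or has fixed endpoints. We write $\ell_c(\theta)$ for the length of the $g^\theta$-geodesic homotopic to $c$. Two families $\CA$ and $\CA'$ are \emph{linked} if $\CA'$ lies within distance $3r$ of $\CA\cup\iota\CA$, and $\CA$ lies within distance $3r$ of $\CA'\cup\iota\CA'$.

\begin{lemma}\label{osc}
Suppose that $\CA$ and $\CA'$ are not linked. Let
\[
\Psi=\sum_{c\in\CA}\mu_c\ell_c-\sum_{c\in\CA'}\mu'_c\ell_c,\qquad \mu_c,\mu_c'\in[\mu,2\mu],\quad \mu\ge N^{3/4}.
\]
Then $\E(ue^{i\Psi})$ is negligible for every slow $u$.
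\end{lemma}

\begin{proof}
We may assume that a point of $\CA$ is at distance more than $3r$ from $\CA'\cup\iota\CA'$. On an arc of length $r$ through this point, some $\chi_{l,j}$ has integral at least $r/J_l$. Its support has diameter at most $r$, so $\psi_{l,j}$ vanishes on $\CA'$.

The first variation formula gives $\partial_{\theta_j}\ell_c(0)=\int_c\psi_{l,j}\ge0$. Hence $\partial_{\theta_j}\Psi\ge\mu r/J_l$ at $\theta=0$. As $\Psi/\mu$ is slow, half of this bound holds for all $\theta$. Each integration by parts in $\theta_j$ gains $\mu^{-1}N^{1/2+o(1)}\le N^{-1/4+o(1)}$.
\end{proof}

Let $\CS$ be the group of isometries of $SM$ generated by $v\mapsto-v$ and $d\iota$. Let $\dot\CA$ be the set of unit tangent vectors of $\CA$. We put $L=c_0l$, where $c_0>0$ is so small that two orbits which start $r^{1/2}$-close in $SM$ stay $r^{1/4}$-close for $|t|\le4L$. Notice that $L\asymp T^{2/3}$.

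\begin{lemma}\label{count}
Let $\CA$ be a family, and $c$ a geodesic of length in $[T-3,T+3]$ which lies within $3r$ of $\CA\cup\iota\CA$. Then every unit arc of $c$ has a tangent vector within $CTr$ of $\CS\dot\CA$. The number of such $c$ which are closed, or which have given endpoints, is at most $\exp(T^{2/5})$.
\end{lemma}

\begin{proof}
Cut $\CA\cup\iota\CA$ into pieces of length at most one, and lift a unit arc of $c$ to $\widetilde M$. Only $\CO(T)$ lifts of the pieces come within a bounded distance of it. One of them is therefore $3r$-close to two points of the arc which are at least $1/CT$ apart. Its direction then agrees with that of the arc, up to a sign and an error $CTr$. This is the first claim.

It follows that the lift of $c$ stays, for a time $L$, within a bounded distance of the complete geodesic which extends this piece. Tile $\widetilde M$ by translates of a bounded fundamental domain. Once the tile containing $c(jL)$ is known, there are $\CO(T)$ possible pieces, and so $\CO(T)$ possible tiles for $c((j+1)L)$. The last, incomplete step leaves $\CO(T^2)$ possibilities. The first and last tiles determine the homotopy class of $c$, hence $c$ itself. So the number in question is at most $(CT)^{CT/L}\le\exp(T^{2/5})$.
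\end{proof}

The next lemma turns a bound for $\E$ into a bound for most $\omega$ which holds for all $b$ at once.

\begin{lemma}\label{as}
Let $X(g,b)$ take values in a Banach space and be entire in $b\in C^m(M;\C)$. Let $Y(g,b)>0$ be continuous in $b$. Both are measurable in $g$ and may depend on $N$. Assume that for every $R'$ and all large $N$,
\begin{equation}\label{hyp}
\E\|X(g^\theta,b)\|^2\le Y(g^{\theta'},b')
\end{equation}
for all $g\in\CM$ and all $\theta'$, whenever $\|b\|_\infty\le R$, $\|b\|_{C^m}\le R'$ and $\|b'-b\|_\infty\le2/T$.

Then there is $m'\ge m$ with the following property. For every $R'$, all large $N$ and all $B\ge1$, outside a set of $\omega$ of probability at most $\exp(T^{1/3})/B$,
\[
\|X(g_\omega,b)\|^2\le B\,Y(g_\omega,b)\quad\text{for all $b$ with }\|b\|_\infty\le R-1,\ \|b\|_{C^{m'}}\le R' .
\]
\end{lemma}

\begin{proof}
Let $(e_j)_{j\ge1}$ be an orthonormal eigenbasis of $\Delta_{g_0}$, in the usual order. Put $\epsilon_j=j^{-2}\|e_j\|_{C^m}^{-1}$ and
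\[
\mathcal K=\Big\{\sum z_je_j;\ |z_j|\le\frac{\epsilon_j}{10T}\Big\}.
\]
The $\epsilon_j$ decay at most polynomially. So for large $m'$ the coefficients of the functions $b$ in the conclusion are $\CO(j^{-4}\epsilon_j)$. These functions are covered by $\exp(CT^{1/4}\log T)$ translates $b_0+\mathcal K$, each containing one of them.

Fix such a translate and $g\in\CM$. Let $y$ be the infimum of $Y(g^{\theta'},b')$ over all $\theta'$ and all $b'\in b_0+\mathcal K$. By (\ref{hyp}), the map $b\mapsto X(g^\theta,b)$, with values in $L^2(\E)$, is bounded by $y^{1/2}$ for $\|b-b_0\|_{C^m}\le1/T$. By Cauchy's inequality and polarization, the symmetric $p$-linear term of its Taylor series at $b_0$ has norm at most $(eT)^py^{1/2}$. Expand each term in the $e_j$ and use $\sum\epsilon_j\|e_j\|_{C^m}/10\le1/6$. This gives
\[
\Big(\E\sup_{b\in b_0+\mathcal K}\|X(g^\theta,b)\|^2\Big)^{1/2}\le\sum_{p\ge0}(e/6)^py^{1/2}\le2y^{1/2}.
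\]

Call a metric bad if $\|X\|^2>BY$ for some $b\in b_0+\mathcal K$. By Markov's inequality, for each $g\in\CM$ the metric $g^\theta$ is bad with probability at most $4/B$. Now choose $g$ at random as in (A3), except that its coefficients of level $l$ are uniform in $[-1-\eta,1+\eta]$. The level $l$ coefficients of $g^\theta$ then have density $(2+2\eta)^{-J_l}\ge\frac12\,2^{-J_l}$ on $[-1,1]^{J_l}$. Hence $g_\omega$ is bad with probability at most $8/B$. We conclude by summing over the translates.
\end{proof}

\section{The norm of the propagator}

\begin{proposition}\label{norm}
For almost every $\omega$ the following holds. For every $K$ and every bounded set $\mathcal B\subset C^\infty(M;\C)$, we have for all large integers $N$
\[
\|S(N,g_\omega,b)\|\le N^ne^{T\Lambda(\re b)},\qquad b\in\mathcal B .
\]
\end{proposition}

\begin{proof}
All our metrics give uniformly equivalent norms on $L^2(M)$. Fix $g\in\CM$, and fix $x,y$ in a fundamental domain $\mathcal F$. The squared modulus of (\ref{ker}) is a sum over pairs of geodesics from $y$ to $x$. By Lemma \ref{osc} and (\ref{slowexp}), the pairs which are not linked make a negligible contribution to its expectation. For the linked pairs we use $2|\beta\beta'|\le|\beta|^2+|\beta'|^2$. By Lemma \ref{count}, each geodesic is linked to only $N^{o(1)}$ others.

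We integrate in $x,y$ and bound the operator norm by the Hilbert--Schmidt norm. Up to a negligible term,
\begin{equation}\label{HSb}
\E\|S(N,g^\theta,b)\|^2\le N^{n-1+o(1)}\int_{\mathcal F}\int_{|d(x,y)-T|\le1}\CJ^{-1}e^{2\int_y^x\re b}\,dx\,dy ,
\end{equation}
where $x$ now runs over $\widetilde M$ and the right side is computed with $g$.

By (\ref{slowexp}), the integrand changes by a bounded factor when $(g,b)$ is replaced by a pair $(g^{\theta'},b')$ as in Lemma \ref{as}. The domain of integration lies in the shell $|d-T|\le2$ of the new metric. In polar coordinates the factor $\CJ^{-1}$ cancels the density, so the integral is at most $CZ_T(g^{\theta'},\re b')$. Thus (\ref{hyp}) holds with $X=S$ and $Y=N^{n-1/2}Z_T(g,\re b)$.

Apply Lemma \ref{as} with $B=N^2$, and the Borel--Cantelli lemma, for all integers $K,R,R'$. Almost surely, for large $N$ and $b\in\mathcal B$,
\[
\|S(N,g_\omega,b)\|^2\le N^{n+3/2}Z_T(g_\omega,\re b).
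\]
The functions $W\mapsto(2t)^{-1}\log Z_t(g,W)$ are $1$-Lipschitz for the uniform norm. So the convergence in (\ref{Lambda}) is uniform on $\re\mathcal B$, and $Z_T=N^{o(1)}e^{2T\Lambda(\re b)}$. The result follows, since $n+3/2<2n$.
\end{proof}

\section{The size of the trace}

We now show that the sum (\ref{tr}) is, for some $\nu$, as large as its diagonal terms predict. All closed geodesics in this section have length in $[T-3,T+3]$. We write $\gamma\sim\gamma'$ if $\gamma'$ is the image of $\gamma$ under an element of $\CS$. Equivalent geodesics have the same length for all our metrics.

Fix $\epsilon_0>0$ much smaller than the injectivity radii. A pair $(\gamma_1,\gamma_2)$ has a \emph{repetition} if the disjoint union of the circles $\R/\ell_{\gamma_i}\mathbb Z$ contains two disjoint arcs $\alpha,\alpha'$ of length $L$ such that, with suitable orientations, $\alpha'$ is pointwise within $\epsilon_0$ of $\alpha$ or of $\iota\alpha$ in $M$. A \emph{weak repetition} is defined in the same way with $L/2$ and $2\epsilon_0$. Closed geodesics depend slowly on $\theta$, so a repetition for $g$ gives a weak repetition for every $g^\theta$.

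\begin{lemma}\label{rigid}
Suppose that $(\gamma_1,\gamma_2)$ has no repetition. Then $\gamma_1$ is not linked to $\gamma_2$. If $(\gamma_1',\gamma_2')$ is linked to $(\gamma_1,\gamma_2)$, then $\gamma_1'\sim\gamma_1$ and $\gamma_2'\sim\gamma_2$, after possibly exchanging $\gamma_1'$ and $\gamma_2'$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the product of $\CS$ with the disjoint union of the two circles. Define $\pi:\mathcal C\to SM$ by $\pi(\sigma,t)=\sigma\dot\gamma(t)$. We claim that two points of $\mathcal C$ whose images are $r^{1/2}$-close lie on the same component, at distance $\CO(r^{1/2})$.

Suppose that $\dot\gamma(t')$ is $r^{1/2}$-close to $\sigma\dot\gamma(t)$. For some $e\in\{0,1\}$ and one choice of sign, $\gamma(t'+s)$ is then $r^{1/4}$-close to $\iota^e\gamma(t\pm s)$ for $|s|\le4L$. If $t,t'$ are on different circles, this gives a repetition. If they are on the same circle and the sign is negative, one of the ranges $s\in[0,L]$ and $s\in[2L,3L]$ gives two disjoint arcs, and again a repetition.

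In the remaining case we may assume that $p=t'-t$ lies between $0$ and half the length of the circle. If $p>L$, there is a repetition. Let $p_0>0$ be a small constant. If $p_0\le p\le L$, we iterate the shift $\CO(L)$ times to reach a shift in $]L,2L]$, with an error $\CO(Lr^{1/4})$. This is once more a repetition. Thus $p<p_0$. By (A2), $d\iota$ fixes no unit vector when $\iota\neq\mathrm{id}$. So $\sigma=1$ if $p_0$ is small enough, and then $p=\CO(r^{1/2})$. This proves the claim.

The first assertion follows from the claim and Lemma \ref{count}. For the second, $\pi(\mathcal C)$ is invariant under the flow, so by Lemma \ref{count} every tangent vector of $\gamma_i'$ is within $CTr\ll r^{1/2}$ of it. By the claim and continuity, $\gamma_i'$ follows a single component of $\mathcal C$. It is therefore freely homotopic to an iterate of the corresponding geodesic, and thus equal to this iterate. Comparing lengths gives $\gamma_i'\sim\gamma_1$ or $\gamma_i'\sim\gamma_2$. Both classes occur, because each of $\gamma_1,\gamma_2$ has a tangent vector within $CTr$ of $\CS(\dot\gamma_1'\cup\dot\gamma_2')$.
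\end{proof}

Put $w_\gamma=c_\gamma^2e^{2\int_\gamma\re b}$. Let $\Sigma(g,b)$ be the sum of the $w_\gamma$ over $|\ell_\gamma-T|\le2$. Let $\Sigma_{\rm rep}(g,b)$ be the sum of $w_{\gamma_1}w_{\gamma_2}$ over the pairs in this range which have a weak repetition.

To estimate these sums we use standard facts of the thermodynamic formalism \cite{BR,PP,PPS}. Fix $g$, a point $o\in\widetilde M$ and a H\"older function $\Phi$ on $SM$ with pressure $\mathrm P$. The integral $\int_x^y\Phi$ changes by $\CO(1)$ when $x,y$ move by $\CO(1)$. For each $t_0>0$,
\begin{equation}\label{thermo}
\sum_{\gamma\in\Gamma,\ |d(o,\gamma o)-t|\le t_0}e^{\int_o^{\gamma o}\Phi}\le Ce^{t\mathrm P},\qquad
\sum_{|\ell_\gamma-t|\le1/4}e^{\int_\gamma\Phi}\ge\frac{e^{t\mathrm P}}{Ct},
\end{equation}
the first for $t\ge0$ and the second for large $t$. Moreover the equilibrium state is unique and has positive entropy. By the variational principle, $\int\Phi\,d\mu<\mathrm P$ for every invariant probability measure $\mu$. By compactness there is then $c>0$ with
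\begin{equation}\label{gap}
\int_x^y\Phi\le(\mathrm P-c)\,d(x,y)+C .
\end{equation}

\begin{lemma}\label{gibbs}
Fix $g$ and $W\in C^\infty(M;\R)$, put $\Lambda=\Lambda(W)$, and let $\|b-W\|_\infty=\CO(1/T)$. For large $N$,
\[
T^{-C}e^{2\Lambda T}\le\sum_{|\ell_\gamma-T|\le1/4}w_\gamma\le\Sigma\le T^Ce^{2\Lambda T},\qquad
\Sigma_{\rm rep}\le T^Ce^{-cL}e^{4\Lambda T}.
\]
\end{lemma}

\begin{proof}
Take $\Phi=2W-\varphi^u$, so that $\mathrm P=2\Lambda$. Up to a power of $T$, $w_\gamma$ equals $e^{\int_\gamma\Phi}$. Fix a bounded fundamental domain $\mathcal F\ni o$. An oriented arc in $M$ has a lift which starts in $\mathcal F$ and ends in some $\gamma\mathcal F$, and we call $\gamma$ its code. Codes multiply under concatenation, and a closed geodesic is determined by its code. The first inequalities now follow from (\ref{thermo}).

Cut a pair with a weak repetition into at most six arcs, two of which are $\alpha$ and $\alpha'$. There are $\CO(T^C)$ choices for their arrangement and for the integer parts of their lengths. Given the code of $\alpha$, there are $\CO(1)$ possibilities for that of $\alpha'$. We bound the weight of $\alpha'$ by (\ref{gap}), and sum over the codes of all the other arcs by (\ref{thermo}).
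\end{proof}

Let $\mathcal N=\{e^{\sqrt j};\ j\in\N\}$ and $I_N=[N,N+N^{9/10}]$. For $\nu\in I_N$ we consider a sum of the form
\begin{equation}\label{F}
F(\nu,g,b)=\sum_\gamma\alpha_\gamma e^{i\nu\ell_\gamma},\qquad
\alpha_\gamma=c_\gamma e^{\int_\gamma b}\big(\rho(\ell_\gamma-T)+N^{-1/10}v_\gamma\big).
\end{equation}
Here $v_\gamma(\nu,g,b)$ is continuous in $(\nu,g)$, entire in $b$, zero for $|\ell_\gamma-T|>\frac12$, and slow in $\theta$ with the uniformity of Section \ref{wkb}.

\begin{proposition}\label{lower}
Fix $K$, $R$ and such an $F$. For almost every $\omega$ the following holds. Let $W\in C^\infty(M;\R)$ with $\|W\|_\infty\le R-2$, and let $s=1+\CO(1/T)$ be real. For all large $N\in\mathcal N$ there is $\nu\in I_N$ such that
\[
|F(\nu,g_\omega,sW)|\ge T^{-C}e^{T\Lambda(W)} .
\]
\end{proposition}

\begin{proof}
Define the entire function of $b$
\[
X(g,b)=\frac1{|I_N|}\int_{I_N}\sum_{\gamma\not\sim\gamma'}\alpha_\gamma(b)\overline{\alpha_{\gamma'}(\bar b)}\,e^{i\nu(\ell_\gamma-\ell_{\gamma'})}\,d\nu .
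\]
For real $b$, the mean of $|F|^2$ over $I_N$ equals $X$ plus the mean of $\sum|\sum_{\gamma\in\mathfrak c}\alpha_\gamma|^2$, where $\mathfrak c$ runs over the equivalence classes. The leading terms of the $\alpha_\gamma$ are positive when $|\ell_\gamma-T|\le\frac14$. Hence
\begin{equation}\label{diag}
\sup_{I_N}|F|^2\ge c\sum_{|\ell_\gamma-T|\le1/4}w_\gamma-|X| .
\end{equation}

Fix $g\in\CM$ and a complex $b$. Then $\E|X(g^\theta,b)|^2$ is an average over $\nu,\nu'\in I_N$ of a sum over $\gamma_1\not\sim\gamma_2$ and $\gamma_3\not\sim\gamma_4$, with phase
\[
\nu\ell_{\gamma_1}+\nu'\ell_{\gamma_4}-\nu\ell_{\gamma_2}-\nu'\ell_{\gamma_3}.
\]
Only geodesics whose $g$-length is in $[T-1,T+1]$ occur. By (\ref{slowexp}), the amplitude is bounded by $C(w_{\gamma_1}w_{\gamma_4}+w_{\gamma_2}w_{\gamma_3})$, with weights computed for $g$. Put $\CA=(\gamma_1,\gamma_4)$ and $\CA'=(\gamma_2,\gamma_3)$. There are three kinds of terms.

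\begin{itemize}
\item $\CA$ and $\CA'$ are not linked. These terms are negligible by Lemma \ref{osc}.
\item They are linked, and one of them has no repetition. By Lemma \ref{rigid}, $\gamma_3\sim\gamma_1$ and $\gamma_2\sim\gamma_4$, and $\gamma_1$ is not linked to $\gamma_4$. The phase is $(\nu-\nu')(\ell_{\gamma_1}-\ell_{\gamma_4})$. By Lemma \ref{osc}, the region $|\nu-\nu'|\ge N^{3/4}$ is negligible. The rest of $I_N^2$ has relative measure $\CO(N^{-3/20})$, and each $\CA$ has boundedly many partners $\CA'$ of this kind, and conversely.
\item They are linked, and both have a repetition. By Lemma \ref{count}, each pair is linked to at most $\exp(2T^{2/5})$ others.
\end{itemize}

The weights change by bounded factors when $(g,b)$ is replaced by $(g^{\theta'},b')$. Therefore (\ref{hyp}) holds with
\[
Y=e^{\sqrt T}\Sigma_{\rm rep}+N^{-1/8}\Sigma^2+N^{-A}.
\]
Apply Lemma \ref{as} with $B=e^{\sqrt T}$. For $N=e^{\sqrt j}$ we have $T=K\sqrt j$, so the exceptional probabilities $\exp(T^{1/3}-T^{1/2})$ are summable. Almost surely, for every integer $R'$, we get $|X|^2\le e^{\sqrt T}Y$ for all large $N\in\mathcal N$ and all $b$ as in that lemma.

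For $b=sW$, Lemma \ref{gibbs} and $L\asymp T^{2/3}$ now give $|X|\le\exp(-cT^{2/3})e^{2T\Lambda(W)}$. We conclude with (\ref{diag}) and the lower bound in Lemma \ref{gibbs}.
\end{proof}

\section{The location of the eigenvalues}

Let $f(\zeta)=\int\rho(t-T)e^{-it\zeta}dt$, so that $S=f(Q)$. When $\im\zeta$ is bounded,
\begin{equation}\label{fb}
|f(\zeta)|\le C_p(1+|\zeta|)^{-p}e^{T\im\zeta}\ \text{ for all }p,\qquad
|f(\zeta)|\ge c\,e^{T\im\zeta}\ \text{ if }|\re\zeta|\le2 .
\end{equation}
We shall apply Proposition \ref{lower} to two sums $F$ for each $(K,R)$. We fix $g=g_\omega$ outside the countably many null sets involved, and outside that of Proposition \ref{norm}. We always take $R$ large compared with the potential at hand.

\subsection*{Upper bounds}

Let $\zeta$ be an eigenvalue of $Q(N,g,b)$ with $|\re\zeta|\le2$, where $N\in\N$ and $b$ lies in a bounded subset of $C^\infty$. Then $|f(\zeta)|\le\|S\|$. Proposition \ref{norm} and (\ref{fb}) give $\im\zeta\le\Lambda(\re b)+(n+1)/K$ for large $N$. Since $K$ is arbitrary,
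\begin{equation}\label{up}
\im\zeta\le\Lambda(\re b)+o(1),\qquad N\to\infty .
\end{equation}
For every $\nu$ we have
\begin{equation}\label{PQ}
P_{h,\lambda h}=h^2\nu^2+2h^2\nu\,Q\Big(\nu,g,\frac{\lambda W}{2h\nu}\Big).
\end{equation}
Given an eigenvalue $z$ with $\re z=E\in[E_1,E_2]$, take $\nu=N=\lfloor\sqrt E/h\rfloor$. The corresponding $\zeta$ has $0\le\re\zeta\le2$, and $\im z/h=2hN\im\zeta$. As $\Lambda$ is Lipschitz, (\ref{up}) gives the upper bound in Theorem \ref{main}.

A number $k$ is an eigenfrequency precisely when
\begin{equation}\label{kQ}
\zeta=\frac{k^2-\nu^2}{2\nu}\ \text{ is an eigenvalue of }\ Q\Big(\nu,g,\frac k\nu a\Big).
\end{equation}
Taking $\nu=N=\lfloor\re k\rfloor$, we get $\limsup\im k\le\Lambda(a)$.

\subsection*{The lower bound in Theorem \ref{main}}

Let $\zeta_j$ be the eigenvalues of $Q$, with their algebraic multiplicities. They satisfy $|\im\zeta_j|\le R$. By Weyl's inequality between eigenvalues and singular values, applied to the resolvent, at most $C(\nu+t)^n$ of them have $|\re\zeta_j|\le t$. Each root space of $S$ for a non-zero eigenvalue is finite dimensional and invariant under $e^{-itQ}$, so it is spanned by root vectors of $Q$. Lidskii's theorem and (\ref{fb}) therefore give, up to a negligible term,
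\begin{equation}\label{lid}
\tr S=\sum_{|\re\zeta_j|\le\nu^{1/3}}f(\zeta_j).
\end{equation}

Fix $E\in\,]E_1,E_2[$ and put $W_E=\lambda W/(2\sqrt E)$. For small $h$, choose $N\in\mathcal N$ such that $s=\sqrt E/(hN)=1+\CO(1/T)$. Let $F(\nu,g,b)$ be the sum (\ref{tr}) for the potential $(N/\nu)b$. It has the form (\ref{F}), and for $b=sW_E$ this potential is the one in (\ref{PQ}).

By Proposition \ref{lower}, $|\tr S|\ge T^{-C}e^{T\Lambda(W_E)}$ for some $\nu\in I_N$. The sum (\ref{lid}) has $\CO(N^n)$ terms, so for one of them
\[
\im\zeta_j\ge\Lambda(W_E)-(n+1)/K .
\]
The corresponding eigenvalue $z$ of $P_{h,\lambda h}$ has $\re z=E+o(1)$ and $\im z/h=(2\sqrt E+o(1))\im\zeta_j$. Since $K$ and $E$ are arbitrary, Theorem \ref{main} is proved.

\subsection*{The lower bound in Theorem \ref{wave}}

Here the potential in (\ref{kQ}) is $\sqrt s\,a$ with $s=s(\zeta)=1+2\zeta/\nu$, so it depends on the spectral parameter. We reduce to constant $s$ by means of a determinant.

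Let $\Pi$ be the spectral projection of $-\Delta_g$ onto $[0,2\nu^2]$, which has rank $\CO(\nu^n)$. Put $Q_s=Q(\nu,g,\sqrt s\,a)$. For $|\zeta|\le\nu^{1/2}$ and $|s-1|\le\frac12$ we have $\re(Q_s+\nu\Pi-\zeta)\ge\nu/3$. So
\[
D(\zeta,s)=\det\big(1-\nu(Q_s+\nu\Pi-\zeta)^{-1}\Pi\big)
\]
is holomorphic there, and $\log|D|\le C\nu^n$. Its zeros in $\zeta$ are the eigenvalues of $Q_s$, with their multiplicities. If $|\im\zeta|\ge R+1$, then $1/D=\det(1+\nu(Q_s-\zeta)^{-1}\Pi)$ gives $\log|D|\ge-C\nu^n\log\nu$. Hence a branch of $\log D$ is $\CO(\nu^{n+1})$ for $|s-1|\le\frac14$ and for $\zeta$ on the segment
\[
\mathcal H=[-\nu^{1/3},\nu^{1/3}]+i(R+2).
\]

For such a constant $s$ we have, up to a negligible term,
\begin{equation}\label{trD}
\tr f(Q_s)=\frac1{2\pi i}\int_{\mathcal H}f'(\zeta)\log D(\zeta,s)\,d\zeta .
\end{equation}
To see this, integrate $f\,\partial_\zeta\log D$ around a rectangle whose upper side is $\mathcal H$, extended by a bounded amount at each end. By Jensen's formula the vertical sides can be placed where $\partial_\zeta\log D$ is polynomially bounded, and there $f$ is negligible. The lower side is negligible when $-\im\zeta$ is a large constant on it. The residue theorem, (\ref{lid}) and an integration by parts give (\ref{trD}).

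Now consider
\[
\mathcal I=\frac1{2\pi i}\int_{\mathcal H}f'(\zeta)\log D(\zeta,s(\zeta))\,d\zeta .
\]
On $\mathcal H$ we have $s(\zeta)-1=\CO(\nu^{-2/3})$, so we may use Taylor's formula at $s=1$. Notice that $\zeta^pf'=f_p'$, where $f_p$ is defined as $f$ is, with $t^{-1}(-i\partial_t)^p(t\rho(t-T))$ in place of $\rho(t-T)$. Formula (\ref{trD}) holds for each $f_p$, and it can be differentiated in $s$ by Cauchy's inequalities. For $p_0$ large we obtain, up to a negligible term,
\[
\mathcal I=\sum_{p\le p_0}\frac{(2/\nu)^p}{p!}\,\partial_s^p\tr f_p(Q_s)\Big|_{s=1}.
\]
Insert (\ref{tr}). Since $f_0=f$, the right side becomes $F(\nu,g,a)$ for a sum $F$ of the form (\ref{F}). By Proposition \ref{lower}, for every large $N\in\mathcal N$ there is $\nu\in I_N$ with
\begin{equation}\label{Ilow}
|\mathcal I|\ge T^{-C}e^{T\Lambda(a)} .
\end{equation}

Suppose that $\limsup\im k<\Lambda(a)-3\delta$ for some $\delta>0$. For $\zeta=\CO(\nu^{1/3})$ we have $k=\nu+\zeta+o(1)$ in (\ref{kQ}). So for large $\nu$, the function $D(\zeta,s(\zeta))$ has no zeros in the discs centered on $\mathcal H$ which reach down to the line $\im\zeta=\Lambda(a)-2\delta$. By the Borel--Carath\'eodory inequality, its logarithm is $\CO(\nu^{n+1})$ between $\mathcal H$ and the line $\im\zeta=\Lambda(a)-\delta$. Moving $\mathcal H$ to that line gives
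\[
|\mathcal I|\le N^{n+2}e^{T(\Lambda(a)-\delta)} .
\]
This contradicts (\ref{Ilow}) when $K\delta>n+2$. Hence $\limsup\im k=\Lambda(a)$.

The formula for the lower limit follows, since $\bar k$ is an eigenfrequency for $-a$. If $a$ is not constant, strict convexity gives $\Lambda(a)+\Lambda(-a)>0$, so the two limits differ. If $a\ge0$ and $a\not\equiv0$, the function $s\mapsto\Lambda(-sa)$ is non-increasing and has a negative derivative at $0$, so $\Lambda(-a)<0$. This proves Theorem \ref{wave}.

\subsection*{Proof of Corollary \ref{que}}

Let $W$ be smooth and real with mean zero, so that $\Lambda(sW)\le Cs^2$ for $|s|\le1$. Let $-\Delta_gu=k^2u$ with $\|u\|=1$, and put $N=\lfloor k\rfloor$ and $\zeta=(k^2-N^2)/2N\in[0,2]$. Consider the entire function
\[
H(s)=\langle S(N,g,sW)u,u\rangle .
\]
For imaginary $s$ the operator $Q$ is selfadjoint, so $|H|\le1$. For $|s|\le K^{-1/2}$ and $N$ large, Proposition \ref{norm} gives $\log|H|\le C\log N$, with $C$ independent of $K$. The two constants theorem in the two half discs yields $\log|H(s)|\le C|s|K^{1/2}\log N$. By Cauchy's inequality, $|H'(0)|\le CK^{1/2}\log N$.

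On the other hand, Duhamel's formula gives
\[
H'(0)=\langle Wu,u\rangle\int t\,\rho(t-T)e^{-it\zeta}\,dt,
\]
and the integral has modulus at least $cK\log N$. Thus $\limsup_{k\to\infty}|\langle Wu,u\rangle|\le CK^{-1/2}$ for every $K$, which proves the corollary.

\end{document}
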